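\documentclass[10pt]{amsart}
\usepackage{xpatch}
\xpatchcmd{\paragraph}{\normalfont}{{\normalfont\bfseries}}{}{}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Current large deviations for the XXZ spin chain with general stochastic boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the thermodynamic limit of the leading eigenvalue of the XXZ spin-$\frac12$ chain with unconstrained non-diagonal boundary couplings, in the regime where it generates the current statistics of the open asymmetric exclusion process. This gives the large deviation function of the current for every forward bias and all boundary rates. Below the maximal current it converges to the function predicted by Bodineau and Derrida. Above the maximal current it grows linearly with the length of the chain, with a coefficient given by a quadratic obstacle problem. In the maximal current phase we also prove the finite-size formula of Gorissen, Lazarescu, Mallick and Vanderzande for every positive counting field.
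\end{abstract}

\maketitle

\paragraph{Introduction.}
The XXZ chain with arbitrary fields at both ends,
\begin{equation}\label{H}
H=\sum_{k=1}^{N-1}\big(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}+\Delta\sigma^z_k\sigma^z_{k+1}\big)
+\sum_{k=1,N}\big(B_k^z\sigma_k^z+B_k^+\sigma_k^++B_k^-\sigma_k^-\big),
\end{equation}
is integrable \cite{Skl} but has no $U(1)$ symmetry. Unless the couplings obey one of the constraints of \cite{CLSW,Nep}, its Baxter equation has an inhomogeneous term \cite{CYSW,KMN}. Belliard, Pimenta and Slavnov \cite{BPS} obtained the scalar products of the corresponding Bethe vectors as a step towards physical quantities; see \cite{NT,BBR} for later work. A central difficulty in that program is the limit $N\to\infty$ without a constraint. Here we take this limit for the best known observable that requires unconstrained couplings: the current of the asymmetric simple exclusion process (ASEP) between two reservoirs. Its cumulant generating function $E_N(\mu)$ is an eigenvalue of \eqref{H}, and the counting field $\mu$ is the parameter that violates the constraints.

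The large deviations of this current were predicted by Bodineau and Derrida from macroscopic fluctuation theory \cite{BD}. De Gier and Essler \cite{dGE11} recovered the prediction in the low density phase by interpolating between the values of $\mu$ where a constraint holds. Exact cumulants were conjectured in \cite{LM,GLMV}. They were derived, as power series, from Q-operators by Lazarescu and Pasquier \cite{LP}; see also \cite{CN}. Formal continuation of these series led Lazarescu to a complete dynamical phase diagram, reviewed in \cite{Laz,Pro}. We know of no proof of these large $N$ predictions. The closest rigorous results concern systems without reservoirs: hydrodynamic large deviations in the totally asymmetric case \cite{Var,QT}, and one tail of the ASEP with step initial data \cite{DZ}.

We prove the whole phase diagram, for all values of the five rates. The main result is formula \eqref{main} for $\lim E_N(\mu)$. Formula \eqref{Phi} gives the limit of $E_N(N\nu)/N$, which governs currents above the maximal one. Together they determine the rate function \eqref{rate}. On the way we obtain the exact formula \eqref{NLIE} at finite $N$. The proof has two parts. For large currents we replace the inhomogeneous Baxter equation by a homogeneous Wronskian relation, which turns out to be a convex problem. For the other currents we compare the process with systems that satisfy the simplest constraint.
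\\

\paragraph{Exclusion process and boundary couplings.}
Let $n_i\in\{0,1\}$ be the occupation of site $i=1,\dots,N$. Particles jump to empty neighboring sites with rate $1$ to the right and $q$ to the left. They enter and leave site $1$ with rates $\alpha$ and $\gamma$, and leave and enter site $N$ with rates $\beta$ and $\delta$. Throughout,
\[
0\le q<1,\qquad p=1-q,\qquad \alpha,\beta>0,\qquad \gamma,\delta\ge0 .
\]
We use the parameters $a,b\ge0$ and $c,d\in(-1,0]$ defined by
\[
\alpha=\frac{p}{(1+a)(1+c)},\quad \gamma=-ac\,\alpha,\qquad
\beta=\frac{p}{(1+b)(1+d)},\quad \delta=-bd\,\beta .
\]
Let $J_t$ be the net number of particles that have entered through site $1$, and put $g=e^\mu$. Let $L$ be the generator, acting on functions, with the off-diagonal entries $\alpha$ and $\gamma$ replaced by $\alpha g$ and $\gamma/g$. Then
\[
E_N(\mu)=\lim_{t\to\infty}t^{-1}\ln\EE\,e^{\mu J_t}
\]
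is the Perron--Frobenius eigenvalue of $L$. It is simple, analytic and convex in $\mu$, and $E_N(0)=0$. It exceeds every diagonal entry of $L$, so $E_N\ge-\alpha-\delta$. By the G\"artner--Ellis theorem, $J_t/t$ satisfies a large deviation principle with rate function $I_N(j)=\sup_\mu(\mu j-E_N(\mu))$.

If $q\gamma\delta>0$, a diagonal conjugation takes $L^T$ to $\frac{\sqrt q}{2}H$ plus a constant \cite{San,dGE05}. Here $\Delta=(q^{1/2}+q^{-1/2})/2$ and
\begin{gather*}
B_1^z=\frac{2\alpha-2\gamma-p}{2\sqrt q},\qquad B_N^z=\frac{2\delta-2\beta+p}{2\sqrt q},\\
(B_1^+,B_1^-,B_N^+,B_N^-)=\frac2{\sqrt q}\big(\alpha g,\ \gamma/g,\ \delta q^{\frac{N-1}2},\ \beta q^{\frac{1-N}2}\big).
\end{gather*}
The five couplings that remain after a rotation around the $z$ axis are thus independent.

We also use the heights $h_x$ on the bonds $x=0,\dots,N$. They satisfy $h_x-h_{x-1}=\frac12-n_x$. A jump across bond $x$ to the right raises $h_x$ by one, and a jump to the left lowers it by one. In the basic coupling, each bond carries one Poisson clock for each direction and all processes use the same clocks. This preserves the order of the occupations. It also preserves the order of height profiles that differ by integers. Additional forward rings at the ends can only raise the heights, and additional backward rings can only lower them. Hence
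\begin{equation}\label{mono}
E_N(\mu)\ \text{is nondecreasing in}\ \alpha,\beta,-\gamma,-\delta\ \text{if}\ \mu>0,\ \text{and nonincreasing if}\ \mu<0 .
\end{equ}

At fixed $\gamma$, the parameter $a$ is a nonincreasing function of $\alpha$ and takes every positive value. The same holds for $b$ and $\beta$ at fixed $\delta$. By \emph{the system $(a',b')$} we mean the process with the given $q,\gamma,\delta$ and with $\alpha,\beta$ adjusted to these values. The reflection $h_x\mapsto h_{N-x}$ exchanges the two ends and preserves $E_N$. Constants $C$ may depend on the rates and on fixed parameters, but never on $N$.
\\

\paragraph{Transposition.}
Let $a,b>0$ and set
\[
\epsilon(w)=\frac{w-1}{2(w+1)} .
\]
The definitions of $a$ and $b$ give
\begin{equation}\label{bdy}
a\alpha-\gamma-p=\frac\gamma a-\alpha=-\frac{p}{1+a},\qquad
b\beta-\delta=\frac\delta b-\beta+p=\frac{pb}{1+b}.
\end{equation}
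The total bulk jump rates of the configurations $n$ and $1-n$ differ by $p(n_1-n_N)$. Write $L^T$ in the variable $1-n$ and use \eqref{bdy} on the diagonal. The result is the constant $p\epsilon(a)+p\epsilon(b)$ plus the generator with rates $a\alpha,\gamma/a,b\beta,\delta/b$, weighted by $g/a$ per net entry and by $1/b$ per net exit. These rates have parameters $1/a,1/b,c,d$. A diagonal conjugation moves both weights to the left end. Therefore, at fixed $c$ and $d$,
\begin{equation}\label{dual}
E_N(a,b;g)=E_N\big(1/a,1/b;\,g/(ab)\big)+p\epsilon(a)+p\epsilon(b).
\end{equation}
In particular we recover the simplest constrained case \cite{dGE11,Laz}:
\begin{equation}\label{exact}
g=ab\quad\Longrightarrow\quad E_N=p\epsilon(a)+p\epsilon(b),\ \text{with left eigenvector}\ \pi(n)\propto b^{\,n_1+\dots+n_N}.
\end{equation}

\paragraph{Functional relations for the transfer matrix.}
For now let $q\gamma\delta>0$ and $a,b<1$. With $v$ running over $a,b,c,d$, put $A(z)=\prod_v(1-vz)$ and
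\begin{gather}
F(z)=(1+z)^N(1+1/z)^N\frac{(z^2;q)_\infty(z^{-2};q)_\infty}{\prod_v(vz;q)_\infty(v/z;q)_\infty},\label{F}\\
r(z)=\frac{F(z)}{F(qz)}=q^{N-1}\Big(\frac{1+z}{1+qz}\Big)^{2N}\frac{1-z^2}{1-q^2z^2}\prod_v\frac{qz-v}{1-vz}.\nonumber
\end{gather}
Here $(z;q)_\infty=\prod_{k\ge0}(1-zq^k)$. Note that $r(z)\,r(1/(qz))=1$ and $0<r(0)<1$.

Let $t(u)$ be the homogeneous double-row transfer matrix in the notation of \cite{BPS}, whose deformation parameter is our $q^{1/2}$. In the variable $z=-u^2$, the coefficient $\phi(u)$ in their Baxter equation is proportional to
\[
z^{-N-2}A(z)(1+qz)^{2N}\frac{1-q^2z^2}{1-qz^2},
\]
and $\phi(q^{-1/2}u^{-1})=r(z)\phi(u)$. Let $\Lambda(z)$ be the eigenvalue of $t(u)/\phi(u)$ on the Perron--Frobenius vector. It is analytic in $g$. We quote the following standard properties \cite{Skl,CYSW,KMN}:
\begin{enumerate}
\item[(i)] $\Lambda(z)A(z)(1+qz)^{2N}(1-q^2z^2)$ is a polynomial, and $\Lambda(0)=g+r(0)/g$;
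\item[(ii)] $\Lambda(z)=r(z)\Lambda(1/(qz))$;
\item[(iii)] $\Lambda(\pm1)=1$, and $\Lambda(z)\Lambda(1/z)=1+O\big((1+z)^{2N+1}\big)$ at $z=-1$;
\item[(iv)] $E_N=\frac p2\Lambda'(-1)$.
\end{enumerate}
Property (ii) is crossing symmetry. The second part of (iii) is the homogeneous limit of the fusion identities at the inhomogeneities. At $g=1$ we are in a constrained case with no Bethe roots \cite{CLSW,Nep,dGE05,LP}, and
\begin{enumerate}
\item[(v)] $\Lambda(z)=1+r(z)$ for $g=1$.
\end{enumerate}
We do not use completeness of the Bethe ansatz, nor any hypothesis on the Bethe roots.
\\

\paragraph{Homogeneous Wronskian relation.}
Let $g$ be close to $1$. We first solve
\begin{equation}\label{TQ}
\Lambda(z)P(qz)=gP(z)+g^{-1}r(z)P(q^2z),\qquad P(0)=1 .
\end{equation}
Choose a closed disc of radius slightly larger than $1$ on which $\Lambda$ and $r$ are analytic. Consider the operator
\[
P\mapsto gP(z)-\Lambda(z)P(qz)+g^{-1}r(z)P(q^2z)
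\]
on the functions of its disc algebra that vanish at $0$. It is $g$ times the identity plus a compact operator. It is triangular on monomials, with diagonal entries $(1-q^k)(g-r(0)q^k/g)\ne0$ for $k\geq1$. Hence it is invertible. By (i), equation \eqref{TQ} then has a unique solution. This solution is analytic in $g$, and by (v) it equals $1$ at $g=1$. The equation continues $P$ meromorphically to the plane, and shows that $A(z)P(z)$ is analytic for $|z|<1/q$.

Put $\cW(z)=g^2P(z)P(1/z)-P(qz)P(q/z)$. Write \eqref{TQ} at $z$ and at $1/(qz)$, and eliminate $\Lambda$ using (ii). This gives $\cW(z)=r(z)\cW(qz)$. Thus $\cW/F$ is invariant under $z\mapsto qz$ and under $z\mapsto1/z$.

On the fundamental annulus $q<|z|\le1$, both $A(1/z)\cW(z)$ and $A(1/z)F(z)$ are analytic. The second function has only four zeros there: simple ones at $\pm\sqrt q$, a double one at $1$, and one of order $2N+2$ at $-1$. Near $z=\pm1$, equation \eqref{TQ} gives
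\[
\cW(z)=P(qz)P(q/z)\big(\Lambda(z)\Lambda(1/z)-1\big)+O(r(z)).
\]
By (iii), $\cW/F$ therefore has at most a simple pole at each of the four points. Each of them is fixed by $z\mapsto1/z$ or by $z\mapsto q/z$, which excludes a simple pole. So $\cW/F$ is a constant $\zeta$:
\begin{equation}\label{Wr}
g^2P(z)P(1/z)-P(qz)P(q/z)=\zeta F(z).
\end{equation}
This is the relation that \cite{LP} obtained from infinite-dimensional auxiliary spaces.
\\

\paragraph{Integral equation for the eigenvalue.}
Write $z=e^{i\theta}$, and let $\langle\cdot\rangle$ be the mean over the unit circle. Let $\cK$ be the operator that annihilates constants and multiplies $z^k$ by $q^{|k|}/(1-q^{|k|})$ for $k\ne0$. It is compact and positive semidefinite, and
\begin{equation}\label{Kb}
\|\cK Y\|_{C^2}\le C\langle Y\rangle\qquad\text{for }Y\ge0 .
\end{equation}

For $g$ near $1$, the function $P$ has no zero in the closed unit disc. Put $G(z)=gP(z)/P(qz)$ and $Y=\ln G(z)+\ln G(1/z)$. Comparing Fourier coefficients gives $\langle Y\rangle=2\mu$ and $\ln P(qz)+\ln P(q/z)=\cK Y$. Hence \eqref{Wr} reads
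\begin{equation}\label{Yeq}
Y=\ln\big(1+\zeta Fe^{-\cK Y}\big).
\end{equation}
By \eqref{TQ}, (iii) and (iv), we have $E_N=\frac p2(\ln G)'(-1)$. Integrate $Y(z)/(1+z)^2$ over a circle of radius slightly larger than $1$. The term $\ln G(1/z)$ contributes nothing, and we obtain $E_N=\frac p8\langle Y/\cos^2\frac\theta2\rangle$.

We now show that this solution extends to all $\zeta\ge0$. Recall that $F\ge0$ on the circle. For any bounded function $\varsigma\ge0$, the equation $U+\varsigma\cK U=0$ forces $U=0$. Indeed,
\[
0\le\langle U\cK U\rangle=-\langle\varsigma(\cK U)^2\rangle\le0,
\]
so $\cK U=0$, and then $U=0$. By the mean value theorem, \eqref{Yeq} therefore has at most one real solution for each $\zeta\geq0$. The same argument shows that the linearization $1+\varsigma\cK$, with $\varsigma=1-e^{-Y}\in[0,1)$, is invertible on continuous functions. So the solution is locally analytic in $\zeta$.

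For $\zeta>0$, the derivative $U=\zeta\partial_\zeta Y$ satisfies $U=\varsigma(1-\cK U)$. It is not zero, and
\[
\langle U\rangle=\langle U\cK U\rangle+\langle\varsigma(1-\cK U)^2\rangle\ge\langle U^2\rangle .
\]
Hence $0<\zeta\partial_\zeta\langle Y\rangle\le1$. At $\zeta=0$ we have $\partial_\zeta\langle Y\rangle=\langle F\rangle>0$. In particular $\langle Y\rangle$ stays bounded on bounded intervals of $\zeta$. By \eqref{Kb} the solution stays in a compact set there, so it exists for all $\zeta\ge0$. Moreover $\langle Y\rangle\to\infty$ as $\zeta\to\infty$, since otherwise \eqref{Kb} and \eqref{Yeq} would force $Y\to\infty$ almost everywhere.

Thus $\mu=\frac12\langle Y\rangle$ is an analytic coordinate on the half-line $\zeta\geq0$. The formula for $E_N$ holds near $\mu=0$ and both sides are analytic, so it holds for all $\mu\ge0$. At fixed $\mu$, both sides are continuous in $q,a,b,c,d$, by the implicit function theorem. This removes the assumption $q\gamma\delta>0$.

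\begin{theorem}\label{T1}
Let $a,b<1$, $N\geq1$ and $\mu\ge0$. There is exactly one number $\zeta\ge0$ and one continuous function $Y\ge0$ on the circle that satisfy the first two equations below, and they give the eigenvalue:
\begin{equation}\label{NLIE}
Y=\ln\big(1+\zeta Fe^{-\cK Y}\big),\qquad \mu=\frac12\langle Y\rangle,\qquad
E_N(\mu)=\frac p8\Big\langle\frac{Y}{\cos^2(\theta/2)}\Big\rangle .
\end{equation}
\end{theorem}

The expansion of \eqref{NLIE} in $\zeta$ is the formula of \cite{GLMV}. By \eqref{dual}, the theorem also covers $a,b>1$ with $g\ge ab$.
\\

\paragraph{Asymptotics for a counting field of order $N$.}
Let $\mu/N\to\nu>0$, and assume first that $a=b=c=d=0$. Put $\ell(\theta)=\ln\cos^2(\theta/2)$ and $F_0=(z^2;q)_\infty(z^{-2};q)_\infty$. With $y_N=Y/N$ and $e^{N\lambda_N}=4^N\zeta$, equation \eqref{Yeq} becomes
\[
y_N=N^{-1}\ln\big(1+F_0\,e^{N(\lambda_N+\ell-\cK y_N)}\big),\qquad\langle y_N\rangle\to2\nu .
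\]
By \eqref{Kb}, the functions $\cK y_N$ are bounded in $C^2$. The numbers $\lambda_N$ are bounded too, since otherwise $\langle y_N\rangle$ would tend to $0$ or $\infty$ along a subsequence. So along a subsequence $y_N$ converges, boundedly and almost everywhere, to a solution of
\begin{equation}\label{obst}
y=(\lambda+\ell-\cK y)_+,\qquad\langle y\rangle=2\nu .
\end{equation}
These are the optimality conditions for the strictly convex problem
\begin{equation}\label{var}
\text{minimize}\quad\tfrac12\langle y\,(1+\cK)y\rangle-\langle y\,\ell\rangle\quad\text{over}\quad y\ge0,\ \langle y\rangle=2\nu .
\end{equation}
Hence the limit $y=y_\nu$ is unique and the whole sequence converges. Near $\theta=\pi$ we have $Y\le(C\cos^2\frac\theta2)^N$, so we may pass to the limit in the formula for $E_N$.

Now take arbitrary boundary rates. By \eqref{mono}, setting $\gamma=\delta=0$ does not decrease $E_N$. It increases $E_N$ by at most $\gamma+\delta$, as one sees by first deleting the corresponding off-diagonal entries of $L$. When $\gamma=\delta=0$, the off-diagonal part of $L$ depends on $g,\alpha,\beta$ only through $g\alpha\beta$, up to diagonal conjugation. Replacing $\alpha$ and $\beta$ by $p$ therefore amounts to bounded shifts of $\mu$ and $E_N$. This reduces the general case to the previous one.

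\begin{theorem}\label{T2}
For all rates and all $\nu>0$, with $y_\nu$ the minimizer of \eqref{var},
\begin{equation}\label{Phi}
\lim_{N\to\infty}\frac{E_N(N\nu)}{N}=\Phi(\nu)=\frac p8\Big\langle\frac{y_\nu}{\cos^2(\theta/2)}\Big\rangle .
\end{equation}
\end{theorem}

We shall need the behavior of $\Phi$ at both ends. As $\nu\to0$, the even function $\cK y_\nu$ is $O(\nu)$ in $C^2$. By \eqref{obst}, the support of $y_\nu$ shrinks to $\theta=0$, and $y_\nu=\frac14\big(\theta_0^2-(1+o(1))\theta^2\big)_+$ with $\theta_0^3\sim12\pi\nu$. Hence
\begin{equation}\label{small}
\Phi(\nu)=\frac{p\nu}4+\frac p{20}\Big(\frac{3\pi}2\Big)^{2/3}\nu^{5/3}\,(1+o(1)).
\end{equation}
Comparing $y_\nu$ with the constant $2\nu$ in \eqref{var} gives $\|y_\nu-2\nu\|_2\le2\|\ell\|_2$. By Fatou's lemma, $\Phi(\nu)/\nu\to\infty$ as $\nu\to\infty$.
\\

\paragraph{Expansion over wedges.}
In this paragraph and the next we fix $g<1$. For a time $T>0$, define
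\[
M(y,x)=\EE\,g^{h_x(T)}\quad\text{for the initial wedge}\quad h_k(0)=|k-y|/2 .
\]
We claim that every initial profile satisfies, uniformly in $T$,
\begin{equation}\label{HL}
\max_y\,g^{h_y(0)}M(y,x)\ \le\ \EE\,g^{h_x(T)}\ \le\ e^{C\sqrt N}\max_y\,g^{h_y(0)}M(y,x).
\end{equation}
The first inequality holds because the profile lies below the wedge through any one of its points. The second is an approximate form of the envelope property of the totally asymmetric process \cite{Sep}; compare \cite{ACH}. We need it at the level of all exponential moments. We obtain it from the labelling of second class particles of Bal\'azs and Sepp\"al\"ainen \cite{BS}.

Take two initial profiles $h^1,h^2$ that differ by integers and have occupations $n^1\le n^2$. Take $h=\min(h^1,h^2)$ as a third initial profile. Run the three processes in the basic coupling, so that $n^1\le n\le n^2$ at all times.

The difference $D_x=h^2_x-h^1_x$ drops by one at each \emph{discrepancy}, that is, at each site where $n^1\neq n^2$. Label the discrepancy at site $x$ by $D_{x-1}$. Discrepancies keep their labels as they move. They can be destroyed at the two ends, but are never created. Call a discrepancy filled if $n=1$ there. It keeps its filling, except that two adjacent discrepancies can exchange fillings when a clock rings on the bond between them. Consequently
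\[
h_x(t)=h^1_x(t)+\mathfrak h_t\big(D_x(t)\big),\qquad \mathfrak h_0(k)=\min(k,0),
\]
where the increment $\mathfrak h_t(k)-\mathfrak h_t(k-1)\in\{0,1\}$ is the filling of label $k$. The filling of a destroyed label stays frozen. The value $\mathfrak h(k)$ changes only while labels $k$ and $k+1$ are adjacent. It then moves up with rate $1$ and down with rate $q$, whenever the increments allow it. Hence
\[
h_x(t)=\min\big(h^1_x(t),h^2_x(t)\big)-\mathfrak d_t\big(D_x(t)\big),\qquad \mathfrak d_t(k)=\min(k,0)-\mathfrak h_t(k).
\]
The numbers $\mathfrak d_t(k)$ are the lengths of the diagonals of a Young diagram $\Gamma_t$ inside a fixed rectangle, and $\Gamma_0$ is empty.

Rings between two discrepancies do not affect $h^1$ or $h^2$. So, conditionally on the trajectories of $h^1$ and $h^2$, each diagonal of $\Gamma_t$ is updated during prescribed time intervals by independent clocks. Boxes are added with rate $q$ and removed with rate $1$. Every such update preserves inclusion of diagrams and is reversible for the weight $q^{|\Gamma|}$. Hence $\Gamma_t$ is stochastically dominated by a diagram with law proportional to $q^{|\Gamma|}$. No diagonal is longer than the side of the Durfee square. The conditional expectation of $g^{-\mathfrak d}$ is therefore at most
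\[
C_0=\sum_{k\ge0}\frac{g^{-k}q^{k^2}}{(1-q)^2\cdots(1-q^k)^2}<\infty .
\]
We conclude that
\begin{equation}\label{two}
\EE\,g^{h_x(T)}\le C_0\big(\EE\,g^{h^1_x(T)}+\EE\,g^{h^2_x(T)}\big).
\end{equation}

Now let $h$ be any initial profile. Choose $O(\sqrt N)$ points $0=y_1<y_2<\dots$, ending at $N$, with gaps at most $\sqrt N$. Let $h'$ be the minimum of the wedges through $h$ at these points. Then $h\ge h'-\lceil\sqrt N\rceil$. The first wedge has particles only on $[1,y_1]$, while the minimum of the others fills $[1,y_2]$. So \eqref{two} splits off the first wedge, and likewise each of the following ones. This proves \eqref{HL}.

Iterating \eqref{HL} with the Markov property gives two criteria:
\begin{align}
&\psi>0,\ \ \psi(y)M(y,x)\le R\,\psi(x)\ \text{for all }x,y&&\Longrightarrow\quad e^{TE_N}\le e^{C\sqrt N}R,\label{up}\\
&x_0,x_1,\dots,x_k=x_0\ \text{any cycle}&&\Longrightarrow\quad e^{kTE_N}\ge\prod_{i=1}^kM(x_{i-1},x_i).\label{low}
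\end{align}

\paragraph{Asymptotics for a negative counting field.}
For $m\ge\sqrt g$, put
\[
E_{(m)}=p\epsilon(m)+p\epsilon(g/m)=\frac{p(g-1)}{1+g+m+g/m},\qquad \vartheta=\sqrt g\,\frac{m+1}{m+g}\in(\sqrt g,1].
\]
The number $E_{(m)}$ is strictly increasing in $m$, and $\vartheta=1$ only for $m=\sqrt g$. The system $(m,g/m)$ satisfies \eqref{exact}. Start it from the Bernoulli measure $\pi$ with $h_0=0$. Then $\EE\,g^{h_x(t)}=e^{tE_{(m)}}\vartheta^x$ for all $t\geq0$. Averaging \eqref{HL} over $\pi$, and bounding the maximum by a sum, we find for this system
\begin{equation}\label{ref}
\max_y\vartheta^yM(y,x)\le e^{TE_{(m)}}\vartheta^x\le e^{C\sqrt N}\max_y\vartheta^yM(y,x).
\end{equation}

We transfer \eqref{ref} to other systems by taking $T=\eta N$ with $\eta$ small and fixed. The change of $h_x$ is bounded by the number of rings on bond $x$. Therefore
\[
e^{-CT}g^{|x-y|/2}\le M(y,x)\le e^{CT}g^{|x-y|/2},\qquad \EE\,g^{2h_x(T)}\le e^{CT}.
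\]
Since $\vartheta>\sqrt g$, for small $\eta$ there is $c_0>0$ such that
\begin{equation}\label{long}
M(y,x)\le e^{TE_{(m)}-c_0N}\vartheta^{|x-y|}\qquad\text{if }|x-y|\ge N/8 .
\end{equation}
Bonds at distance more than $N/8$ from $x$ can influence $h_x(T)$ only through a chain of successive rings on consecutive bonds. Such a chain has probability at most $(C\eta)^{N/8}$. By the Cauchy--Schwarz inequality and the bounds above, for small $\eta$ and large $N$ we get \emph{locality}: changing the system at distance more than $N/8$ from $x$ changes $M(y,x)$ by at most a factor $2$.

From now on let $m=\max(a,b,\sqrt g)$. For the upper bound on $E_N$, \eqref{mono} allows us to pass to the system $(m,m)$. Put $\psi(x)=\vartheta^{-|x-N/2|}$. If $y\le N/2$ and $|x-y|<N/8$, then locality and \eqref{ref} give
\[
\psi(y)M(y,x)\le2e^{TE_{(m)}}\vartheta^{x-N/2}\le2e^{TE_{(m)}}\psi(x).
\]
The case $y\ge N/2$ follows by reflection. For $|x-y|\ge N/8$ the same bound follows from \eqref{long}. By \eqref{up}, $E_N\le E_{(m)}+CN^{-1/2}$.

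For the lower bound we may assume $a\geq b$. In the system $(m,g/m)$, inequality \eqref{ref} provides for each $x$ a point $y(x)$ such that
\begin{equation}\label{pred}
M(y(x),x)\ge e^{TE_{(m)}-C\sqrt N}\vartheta^{x-y(x)} .
\end{equation}
By \eqref{long}, $|y(x)-x|<N/8$.

Suppose that $a>\sqrt g$, so that $m=a$. For $N/4\le x\le N/2$, use locality to compare with the system $(\sqrt g,\sqrt g)$. This gives $M(y,x)\le2e^{TE_{(\sqrt g)}}$. Since $E_{(\sqrt g)}<E_{(m)}$, inequality \eqref{pred} forces $y(x)<x$ for large $N$. So $x\mapsto y(x)$ maps $[0,N/2]$ into itself, and has a cycle there. The powers of $\vartheta$ cancel along this cycle. By locality, the same entries of $M$ for the system $(a,b)$ differ by at most a factor $2$. Now \eqref{low} gives $E_N\ge E_{(m)}-CN^{-1/2}$.

Suppose instead that $a\le\sqrt g$, so that $\vartheta=1$. Take $x=\lfloor N/2\rfloor$ and $y=y(x)$. By locality and reflection, the entries $M(y,x)$ and $M(x,y)$ of either system are within a factor $2$ of one and the same quantity for the process on $\mathbb Z$. Applying \eqref{low} to the cycle $x,y,x$ gives the same lower bound. We have proved
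\begin{equation}\label{neg}
E_N(\mu)=p\epsilon(m)+p\epsilon(g/m)+O(N^{-1/2}),\qquad m=\max(a,b,\sqrt g),\quad g<1 .
\end{equation}

\paragraph{Asymptotics for a positive counting field.}
Let $g>1$ and $a\ge b$. For $g<ab$ the limit follows from \eqref{dual} and \eqref{neg}. We now show that
\begin{equation}\label{pos}
\lim E_N(\mu)=p\epsilon(a)+p\epsilon(g/a)\qquad\text{if }g>1\text{ and } ab\le g\le a .
\end{equation}
The lower bound holds at every $N$: raise $b$ to $g/a$, and use \eqref{mono} and \eqref{exact}.

For the upper bound we drain the system. Let $\rho_i$ decrease linearly in $i$ from $\rho_1=g/(g+a)\le\frac12$ to a small fixed $\rho_N>0$. Put $w_i=\rho_i/(1-\rho_i)$ and $\kappa_i=\ln(w_i/w_{i+1})=O(1/N)$. Modify the process in two ways. Replace $(\beta,\delta)$ by $(\tilde\beta,0)$, where $\tilde\beta=\max(\beta,1)$. Also remove particles from each site $i<N$ with rate $p\kappa_i(1-\rho_i)(1-2\rho_i)\ge0$, without counting them in $J_t$. In the basic coupling the modified process has fewer particles, and hence a larger $J_t$. So its weighted generator $\tilde L$ has leading eigenvalue $\tilde E\ge E_N$.

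Let $\pi$ be the product measure with densities $\rho_i$, and put $V=\pi\tilde L/\pi$. The bulk terms of order one telescope. Using \eqref{bdy} and $w_1=g/a$, we get
\begin{multline}\label{V}
V(n)=-\frac p{1+a}+\tilde\beta w_N(1-n_N)+(p-\tilde\beta)n_N\\
+\sum_{i<N}\kappa_i\big(n_{i+1}-qn_i-pn_in_{i+1}+p(1-2\rho_i)(\rho_i-n_i)\big)+O(1/N).
\end{multline}
Both $V$ and $\tilde L1$ are bounded uniformly in $N$.

Fix $s\in(\frac12,1)$. Write the positive right eigenvector of $\tilde L$ as $f^s$, normalized so that $\mathsf P=f\pi$ is a probability measure. Then $\tilde E=\sum_n\pi f^{1-s}\tilde Lf^s$. Apply to each off-diagonal term the arithmetic-geometric mean inequality in the form
\[
u^{1-s}v^s\le(1-s)u+sv-(1-s)(\sqrt u-\sqrt v)^2 .
\]
This yields
\begin{equation}\label{DV}
\tilde E\le\mathsf P\big(sV+(1-s)\tilde L1\big)-(1-s)\sum_{n\ne n'}\pi(n)\tilde L_{nn'}\big(\sqrt{f(n)}-\sqrt{f(n')}\big)^2 .
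\end{equation}

Next comes a one-block argument in the manner of \cite{GPV}. Since $\tilde E$ is bounded below, the last sum in \eqref{DV} is $O(1)$. Exchanging sites $i$ and $i+1$ changes $\pi$ by a factor $1+O(1/N)$. So the squared Hellinger distances between $\mathsf P$ and its images under these exchanges also have sum $O(1)$. Their total variation distances are then $O(N^{-1/2})$ on average over $i$. Hence, for fixed $k$ and on average over $i$, the law of $(n_i,\dots,n_{i+k})$ is asymptotically exchangeable.

Put $\bar n_i=\mathsf P(n_i)$. The variance of the mean of this block is nonnegative. So, with errors that vanish on average over $i$,
\[
\mathsf P(n_{i+1})=\bar n_i+o(1),\qquad \mathsf P(n_in_{i+1})\ge\bar n_i^{\,2}-O(1/k)-o(1).
\]
Up to these errors, the expectation of the $i$-th term of the sum in \eqref{V} is at most
\[
p\kappa_i\big(\bar n_i(1-\bar n_i)+(1-2\rho_i)(\rho_i-\bar n_i)\big)=p\kappa_i\big(\rho_i(1-\rho_i)-(\bar n_i-\rho_i)^2\big).
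\]
Also $\sum_i\kappa_i\rho_i(1-\rho_i)\to\rho_1-\rho_N$. Letting $N\to\infty$ and then $k\to\infty$, we obtain
\[
\limsup\mathsf P(V)\le p\rho_1-\frac p{1+a}+\tilde\beta w_N .
\]
Finally let $s\to1$ in \eqref{DV}, and then $\rho_N\to0$. Since $\rho_1-1/(1+a)=\epsilon(g/a)+\epsilon(a)$, this proves \eqref{pos}.
\\

\paragraph{Large deviation formula.}
We can now assemble the result. Assume $a\ge b$, which is no restriction. For $0<w\le1$ define
\begin{equation}\label{param}
\begin{aligned}
g(w)&=w\,\max(a,w)\,\max(1,bw),\\
\mathcal E(w)&=p\Big(\epsilon(w)+\epsilon\big(\max(a,w)\big)+\big(\epsilon(b)+\epsilon(w)\big)_+\Big).
\end{aligned}
\end{equation}
The function $g(w)$ increases from $0$ to $g_c=\max(1,a)\max(1,b)$. The slope $d\mathcal E/d\ln g$ equals $pw/(1+w)^2$.

Formulas \eqref{neg}, \eqref{dual} and \eqref{pos}, together with $E_N(0)=0$, cover every $g<g_c$. In each case they give $E_N(\ln g(w))\to\mathcal E(w)$. As $g\to g_c$, the slope of this limit tends to $p/4$. By convexity, the tangent line at $g_c$ is a lower bound for $\liminf E_N$ when $g\geq g_c$. On the other hand, convexity and Theorem \ref{T2} give, for every fixed $\mu$ and $\nu>0$,
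\[
\limsup E_N'(\mu)\le\limsup\frac{E_N(N\nu)-E_N(\mu)}{N\nu-\mu}\le\frac{\Phi(\nu)}\nu .
\]
By \eqref{small}, the right-hand side tends to $p/4$ as $\nu\to0$. So the tangent line is also an upper bound.

\begin{theorem}\label{T3}
Let $0\le q<1$, $\alpha,\beta>0$ and $\gamma,\delta\ge0$, with $a\ge b$. For every $g=e^\mu>0$,
\begin{equation}\label{main}
\lim_{N\to\infty}\frac{E_N(\mu)}{1-q}=
\begin{cases}
2\epsilon(\sqrt g),& a^2\le g\le1,\\[2pt]
\epsilon(a)+\epsilon(b)+2\epsilon\big(\sqrt{g/(ab)}\big),& b\geq1,\ \ a/b\le g\le ab,\\[2pt]
\epsilon(\max(1,a))+\epsilon(\max(1,b))+\frac14\ln(g/g_c),& g\ge g_c,\\[2pt]
\epsilon(a)+\epsilon(g/a),&\text{otherwise}.
\end{cases}
\end{equation}
\end{theorem}

The four lines are the antishock, shock, maximal current and low density phases of \cite{BD,Laz}. The high density phase is obtained by exchanging $a$ and $b$. The limit does not depend on $c$ or $d$.

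Pointwise convergence of convex functions implies convergence of their Legendre transforms in the interior of the range of limiting slopes. We apply this to Theorem \ref{T3}, and to Theorem \ref{T2} with $\Phi^*(j)=\sup_{\nu>0}(\nu j-\Phi(\nu))$. By \eqref{small} and the superlinear growth of $\Phi$, the function $\Phi^*$ vanishes on $(0,p/4]$ and is finite and positive beyond. Negative currents are impossible if $q\gamma\delta=0$ and $N\geq2$. Otherwise they are covered by the Gallavotti--Cohen symmetry \cite{LS},
\[
I_N(-j)=I_N(j)+j\ln\frac{\alpha\beta}{\gamma\delta q^{N-1}} .
\]

\begin{corollary}
As $N\to\infty$, the rate function of the current satisfies
\begin{equation}\label{rate}
\begin{aligned}
I_N(j)&\to j\ln g(w)-\mathcal E(w)&&\text{for }j=\frac{pw}{(1+w)^2},\ 0<w<1,\\
I_N(j)/N&\to\Phi^*(j)&&\text{for }j\geq p/4,\\
I_N(j)/N&\to\Phi^*(|j|)+|j|\ln(1/q)&&\text{for }j<0,\ \text{if }q\gamma\delta>0 .
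\end{aligned}
\end{equation}
\end{corollary}

By \eqref{small}, $\Phi^*(j)\sim\frac{32\sqrt3}{5\pi}\,p\,(j/p-\frac14)^{5/2}$ as $j\downarrow p/4$. This is the law predicted in \cite{LM,Laz}.
\\

\paragraph{KPZ limit.}
Theorem \ref{T1} also describes the transition at $\mu=0$ in the maximal current phase. Let $a,b<1$ and $\mu=\hat\mu/\sqrt N$ with $\hat\mu>0$. By \eqref{Kb}, $\cK Y\to0$ uniformly. Put $\theta=2x/\sqrt N$. After normalization, $F$ converges to $x^2e^{-x^2}$ and is bounded by a multiple of it. We also have
\[
E_N-\frac{p\mu}4=\frac p8\big\langle Y\tan^2(\theta/2)\big\rangle .
\]
Dominated convergence in \eqref{NLIE} therefore gives
\[
\lim N^{3/2}\Big(\frac{E_N}{p}-\frac\mu4\Big)=\frac1{8\pi}\int_{\mathbb R}x^2\ln\big(1+\xi x^2e^{-x^2}\big)\,dx,
\]
where $\xi>0$ is determined by
\[
\hat\mu=\frac1{2\pi}\int_{\mathbb R}\ln\big(1+\xi x^2e^{-x^2}\big)\,dx .
\]
This is the scaling function of \cite{GLMV}. It does not depend on any of the five rates.
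\\

\paragraph{Conclusion.}
We have determined the leading eigenvalue of the XXZ chain with general stochastic boundaries in the thermodynamic limit, and with it the large deviations of the current of the open ASEP in all phases. The results concern this eigenvalue only, and the formula at finite $N$ covers only the parameters stated with Theorem \ref{T1}. We have not computed correlation functions of the process conditioned on its current. For that problem it is natural to rewrite the determinant of \cite{BPS} in terms of the function $P$, which \eqref{NLIE} controls for all $N$.

\end{document}
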